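\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakJ}{\mathfrak{J}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spe}{sp}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
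\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{problem}{Problem}

\title[Symmetry breaking operators]{Classification of all symmetry breaking operators between principal series for $(GL(n+1,\R),GL(n,\R))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify and construct all symmetry breaking operators, differential or not, between principal series representations of $GL(n+1,\R)$ and $GL(n,\R)$, for every $n$ and all parameters. The space of these operators is dual to the Chow group of an explicit affine variety, and each operator comes from the Rankin--Selberg integrals of a deformation of the two representations. The result extends to irreducible homogeneous vector bundles over arbitrary real flag varieties.

As applications, we determine the zeros of the holomorphic family of Ditlevsen and Frahm, show that they are exactly the parameters of higher multiplicity, and list all multiplicities for $(GL(3,\R),GL(2,\R))$.
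\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $G'\subset G$ be real reductive groups. The restriction of a representation $\pi$ of $G$ to $G'$ is studied through the spaces $\Hom_{G'}(\pi,\tau)$, whose elements are called \emph{symmetry breaking operators} (SBOs). Kobayashi's program \cite{Ko15} asks for their classification and construction. The basic case is that of principal series, since every irreducible representation is both a submodule and a quotient of one. In real rank one this case is the subject of \cite{KS15,KS18,FW20}.

This paper deals with the higher rank pair
\[
(G,G')=(GL(n+1,\R),GL(n,\R)).
\]
For irreducible representations the multiplicity is at most one \cite{SZ12}, and Ditlevsen--Frahm \cite{DF} gave a holomorphic family of SBOs between principal series. At reducible parameters the family can vanish and further operators appear. For $n=2$, the \emph{differential} SBOs were classified by Ditlevsen--Labriet \cite{DL} and by Ditlevsen--Kubo--P\'erez-Vald\'es \cite{DKP}. Here we treat all SBOs and all $n$.

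\subsection{Classification of SBOs}

For $(\xi,\lambda)\in(\Z/2\Z)^{n+1}\times\C^{n+1}$ and $(\eta,\nu)\in(\Z/2\Z)^n\times\C^n$ put
\[
I(\xi,\lambda)=|\cdot|^{\lambda_1}\sgn^{\xi_1}\times\dots\times|\cdot|^{\lambda_{n+1}}\sgn^{\xi_{n+1}},\qquad
J(\eta,\nu)=|\cdot|^{\nu_1}\sgn^{\eta_1}\times\dots\times|\cdot|^{\nu_n}\sgn^{\eta_n}.
\]

\begin{problem}\label{prob}
For arbitrary parameters:
\begin{enumerate}
\item determine the dimension of $\Hom_{G'}(I(\xi,\lambda),J(\eta,\nu))$;
\item construct all of its elements;
\item decide whether the holomorphic family vanishes.
\end{enumerate}
\end{problem}

Put $m_{ia}=\lambda_i-\nu_a-\frac12$. We define two coordinate subspaces of the complex $(n+1)\times n$ matrices and two groups of complex upper unitriangular matrices, of sizes $n+1$ and $n$:
\begin{align*}
E&=\{\alpha:\ \alpha_{ia}=0\text{ unless }m_{ia}\in\xi_i+\eta_a+2\Z\},\\
H&=\{\alpha:\ \alpha_{ia}=0\text{ unless }m_{ia}\in\N\},\\
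U&=\{u:\ u_{ij}=0\text{ for }i<j\text{ unless }\lambda_j-\lambda_i\in\N_+\},\\
U'&=\{u':\ u'_{ab}=0\text{ for }a<b\text{ unless }\nu_a-\nu_b\in\N_+\}.
\end{align*}
Our answer is given in terms of the affine variety
\begin{equation}\label{eq:Y}
Y=\{(u,u',\alpha)\in U\times U'\times E:\ \alpha\in uH\,{}^tu'\}
\end{equation}
and its Chow group $A_*(Y)$ with complex coefficients.

\begin{thmalph}[See Theorem \ref{thm:class}]\label{A}
For all $n\geq1$ and all parameters,
\[
\Hom_{G'}(I(\xi,\lambda),J(\eta,\nu))\simeq A_*(Y)^*.
\]
\end{thmalph}

Thus the multiplicity is at least the number of irreducible components of $Y$. It depends only on the zero patterns of $E,H,U,U'$, so there are finitely many cases for each $n$. This is a stability statement of the kind studied in \cite{Ko26}. We do not give a closed formula for $\dim A_*(Y)$ for general $n$, but Theorem \ref{thm:class} also expresses $A_*(Y)$ as a quotient of an explicit ideal, from which it can be computed.

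For example, let $n=1$, $I=C^\infty(\R\mathbb{P}^1)$ and $J=\C$. Then $Y=\{u_{12}\alpha_{21}=0\}$ is a pair of lines, and there are two SBOs, the evaluations at $0$ and $\infty$.

\subsection{Construction of SBOs and zeros of the holomorphic family}

We apply translation functors to deformed principal series to obtain modules $P$ and $P'$ that map onto $I(\xi,\lambda)$ and $J(\eta,\nu)^\vee$. Let $z$ be the Rankin--Selberg integral of $P\times P'$ at $s=\frac12$, multiplied by an explicit polynomial.

\begin{thmalph}[See Theorem \ref{thm:cons}]\label{B}
The values of $z$ are equivariant cycle classes on a partial compactification of $Y$. The SBO attached to $\varphi\in A_*(Y)^*$ is given by
\[
\langle A_\varphi f,f'\rangle=\varphi\big(z(\tilde f,\tilde f')|_Y\big),
\]
where $\tilde f$ and $\tilde f'$ are arbitrary lifts of $f\in I(\xi,\lambda)$ and $f'\in J(\eta,\nu)^\vee$.
\end{thmalph}

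Let $\mathbf{A}_{\xi,\lambda}^{\eta,\nu}$ be the holomorphic family of \cite{DF}. That paper finds zeros along affine subspaces of codimension two and leaves the full zero set open.

\begin{thmalph}[See Section \ref{sec:zeros}]\label{C}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $\dim\Hom_{G'}(I(\xi,\lambda),J(\eta,\nu))=1$.
\item[(ii)] $\mathbf{A}_{\xi,\lambda}^{\eta,\nu}\neq0$.
\item[(iii)] The dimension of $E\cap uH\,{}^tu'$ does not depend on $(u,u')\in U\times U'$.
\end{enumerate}
\end{thmalph}

\subsection{Vector bundles over arbitrary flag varieties}

Let $\Sigma$ be a set of indices $i$ for which $\lambda_i-\lambda_{i+1}$ is a positive integer of parity $\xi_i+\xi_{i+1}+1$. Then $I(\xi,\lambda)$ has a quotient $I_\Sigma$ induced from an irreducible finite-dimensional representation of the parabolic subgroup with simple roots $\Sigma$. Dually, let $\Sigma'$ be a set of indices $a$ for which $\nu_{a+1}-\nu_a$ is a positive integer of parity $\eta_a+\eta_{a+1}+1$. It defines a submodule $J^{\Sigma'}$ of $J(\eta,\nu)$. The sections of any irreducible homogeneous vector bundle over a real flag variety of $G$ or $G'$ have this form.

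For $i\in\Sigma$ let $Y_i$ be the variety \eqref{eq:Y} with $(\xi_i,\lambda_i)$ and $(\xi_{i+1},\lambda_{i+1})$ exchanged. Then $Y$ is the zero fibre of the function $u_{i,i+1}$ on $Y_i$, so there is a Gysin map $\spe_i\colon A_*(Y_i)\to A_*(Y)$. Define $Y'_a$ and $\spe'_a$ for $a\in\Sigma'$ in the same way.

\begin{thmalph}[See Section \ref{sec:bundles}]\label{D}
The space $\Hom_{G'}(I_\Sigma,J^{\Sigma'})$ consists of the operators $A_\varphi$ for which $\varphi$ vanishes on the images of $\spe_i$ $(i\in\Sigma)$ and $\spe'_a$ $(a\in\Sigma')$.
\end{thmalph}

\subsection{Case $(G,G')=(GL(3,\R),GL(2,\R))$}

Call a cell $(i,a)$ a \emph{source} if it is allowed in both $E$ and $H$. Call it a \emph{sink} if $m_{ia}\in\Z$ and it is allowed in neither. A \emph{link} is a source together with a sink that lies above it in the same column or to its left in the same row. Its \emph{direction} is the pair of rows, or of columns, that it joins. Two links are \emph{independent} if their sources, their sinks and their directions all differ.

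A parameter is \emph{exceptional} if all $m_{ia}$ are integers, $\lambda_1<\nu_2<\lambda_2<\nu_1<\lambda_3$, and the cells of $E$ are those with $i+a$ odd. Such a parameter has no links.

\begin{thmalph}[See Section \ref{sec:GL3}]\label{E}
For $n=2$ the dimension of $\Hom_{G'}(I(\xi,\lambda),J(\eta,\nu))$ is
\begin{itemize}
\item $1$ if there are no links and the parameter is not exceptional;
\item $4$ if it is exceptional, or if there are exactly two links and they are independent;
\item $3$ if there are exactly three links and two of them are independent;
\item $2$ in all other cases.
\end{itemize}
\end{thmalph}

In particular, the exceptional parameters are components of codimension four of the zero set of $\mathbf{A}_{\xi,\lambda}^{\eta,\nu}$.

\subsection{Relation to other work}

Table \ref{tab} lists the closest earlier results. Higher multiplicities for $p$-adic principal series were studied by Qadri \cite{Qa}.

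\begin{table}[ht]
\caption{SBOs between principal series for $(GL(n+1,\R),GL(n,\R))$}\label{tab}
\begin{tabular}{|c|c|c|c|}
\hline
&Operators&Rank&Parameters\\ \hline
\cite{DF}&all&all $n$&generic\\ \hline
\cite{DL}&differential&all $n$&generic $\lambda$\\ \hline
\cite{DL,DKP}&differential&$n=2$&all\\ \hline
This paper&all&all $n$&all\\ \hline
\end{tabular}
\end{table}

Several ideas in the proof come from elsewhere. The comparison of wall-crossing functors with Bott--Samelson varieties is Soergel's \cite{So90}, and it was developed for quasi-split real groups in \cite{BV21}. The appearance of $(n+1)\times n$ matrices is in line with the relative Langlands duality of \cite{BZSV}. The analytic input is Jacquet's theory \cite{Ja09}. The stratification argument of Section \ref{sec:step3} is that of Atiyah--Bott \cite{AB83}. Proposition \ref{prop:multone} is the real analogue of a $p$-adic theorem of Chan \cite{Ch}, and its proof follows the reduction method of \cite{MW12,Ch,Che}.

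\subsection{Organization of the paper}

Section \ref{sec:setup} introduces the deformed modules. Section \ref{sec:main} defines $z$ and states the classification and construction theorems, which are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}. Sections \ref{sec:zeros}--\ref{sec:GL3} prove Theorems \ref{C}--\ref{E}. Two statements on standard modules are deferred to the appendices.

\medskip\noindent
\textbf{Notation}: $\N=\{0,1,2,\dots\}$, $\N_+=\N\setminus\{0\}$ and $G_m=GL(m,\R)$. Complex numbers with a real difference are compared by their real parts.

\smallskip\noindent
\textbf{Convention}: Representations are Casselman--Wallach representations, and $\times$ is normalized induction from a block upper triangular subgroup. (Induction in \cite{DKP} is unnormalized.) We embed $G'$ in the upper left corner. The embeddings of \cite{DL,DKP} are conjugate to this one.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
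\section{Setup and notation}\label{sec:setup}

In this section we present $I=I(\xi,\lambda)$ as a quotient of a projective object. The same constructions apply to $I'=J(\eta,\nu)^\vee=J(\eta,-\nu)$, and are then marked with a prime. We write $B(\pi,\pi')$ for the space of continuous $G'$-invariant bilinear forms on $\pi\times\pi'$, so that $\Hom_{G'}(\pi,\tau)=B(\pi,\tau^\vee)$. It is left exact in both variables, and hence finite-dimensional by \cite{SZ12}.

\subsection{Blocks and standard modules}

The character $|\cdot|^a\sgn^\epsilon$ has \emph{exponent} $a$. Its \emph{type} is its class modulo the algebraic characters $x\mapsto x^k$. Suppose that $\chi_1,\chi_2$ have different types and exponents $a,b$ with $a-b\in\N$. We write $D(a,b)$ for the irreducible submodule of $\chi_1\times\chi_2$, which is a discrete series representation or a limit of such. The two possible choices of $(\chi_1,\chi_2)$ give the same $D(a,b)$.

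A \emph{block} is some $D(a,b)$, or a character of exponent $a=b$. Two blocks with exponents $(a_1,b_1)$ and $(a_2,b_2)$ commute under $\times$ unless $a_1-a_2$ and $b_1-b_2$ are non-zero integers of the same sign \cite{Sp77}. A \emph{standard module} is a product of blocks along which $\Re(a+b)$ weakly decreases. Its non-zero submodules are generic \cite[\S2]{Ja09}.

\subsection{Deformations}

Divide $\{1,\dots,n+1\}$ into \emph{classes} according to $\lambda_i$ modulo $\Z$. Exchanging adjacent characters of different classes changes neither $I$ nor $Y$, so we assume that the classes are intervals. Let $W$ be the group of permutations preserving each class. Let $w\in W$ be the shortest element for which $\mu_p:=\lambda_{w(p)}$ weakly decreases on each class.

Fix a large integer $N$ and put $\tilde\mu_p=\mu_p+N(n+1-p)$. Let $\calA$ be the category of representations of $G$ with generalized infinitesimal character $\tilde\mu$, which is regular. The completed centre of the enveloping algebra is $R=\C[[x_1,\dots,x_{n+1}]]$. The translation functor $\Phi$ from $\tilde\mu$ to $\mu$ is exact. In a product of blocks it replaces each exponent $\tilde\mu_p$ by $\mu_p$ and keeps the types, also in families.

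For a product of blocks $M\in\calA$, let $\widehat M$ be the pro-object obtained by twisting each block $\delta$ by $|\det|^{y_\delta}$, with $y_\delta$ a formal variable. It is topologically free over $R_M=\C[[(y_\delta)_\delta]]$, and $x_p$ acts as $y_\delta$ if $\tilde\mu_p$ is an exponent of $\delta$. We write $\frakm$ for the maximal ideal of any of our power series rings.

For $\sigma\in W$, let $I_\sigma\in\calA$ be the principal series whose character in position $i=\sigma(p)$ has exponent $\tilde\mu_p$ and the type of $|\cdot|^{\lambda_i}\sgn^{\xi_i}$. Thus $\Phi I_w=I$, and $I_e$ is a standard module. The deformation variable in position $i$ is denoted by $t_i$, so that $x_p$ acts on $\hI_\sigma$ as $t_{\sigma(p)}$.

A standard module $\Delta\in\calA$ determines an involution, with a $2$-cycle $(p\ q)$ for each block $D(\tilde\mu_p,\tilde\mu_q)$. Let $\ell(\Delta)$ be half the sum of its numbers of inversions and of $2$-cycles. Deleting $2$-cycles decreases $\ell$.

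\begin{proposition}\label{prop:flag}
The pro-object $\hI_e$ is projective. A finitely generated projective pro-object $P$ of $\calA$ has a finite increasing filtration in which $P_{\leq k}/P_{\leq k-1}$ is a finite direct sum of modules $\hD$ with $\Delta$ standard and $\ell(\Delta)=k$.
\end{proposition}

This is a standard consequence of localization; see Appendix \ref{app:flag}.

For $M\in\calA$ let $V(M)$ be the dual of the space of continuous Whittaker functionals on $\Phi M$. The functor $V$ is exact and is one-dimensional on products of blocks \cite{CHM00}. For such a product, $V(\widehat M)\simeq R_M$. On $G'$ we use the inverse Whittaker character.

Standard modules span the Grothendieck group of $\calA$. Hence $V(M)$ has the same dimension as the Whittaker space of $M$, or of its translate to any wall. These functors are even isomorphic, because an exact functor is represented by a projective pro-object, which is determined by the dimensions on simple objects.

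\begin{lemma}\label{lem:intertw}
Let $\widehat M$ be a deformed principal series, and let $\widehat M^+$ have the same characters in standard order. There are morphisms between them in both directions whose composites are, up to units, products of factors $x_p-x_q$ with $p,q$ in one class. A morphism into $\widehat M$ that vanishes on $V$ is zero.
\end{lemma}

\begin{proof}
Compose rank one intertwining operators, normalized to be holomorphic and non-zero. In rank one, the composite of the two operators is a non-zero power series in $x_p-x_q$, and it is a unit if $p,q$ lie in different classes. In particular $\widehat M$ embeds in $\widehat M^+$. A non-zero subobject has non-zero image in some $\widehat M^+/\frakm^k$, and the irreducible submodules of this module are generic.
\end{proof}

\subsection{Bott--Samelson modules}

If $p$ and $p+1$ lie in one class, let $s_p=(p\ p+1)$. Let $\theta_p=\theta^{\mathrm{out}}\theta^{\mathrm{on}}$ be the corresponding wall-crossing functor and $\upsilon\colon\mathrm{id}\to\theta_p$ the adjunction map.

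\begin{lemma}\label{lem:wall}
\begin{enumerate}
\item We have $V(\theta_pM)=R\otimes_{R^{s_p}}V(M)$. The map $V(\upsilon)$ is injective, with image $(x_p\otimes1-1\otimes x_{p+1})V(\theta_pM)$.
\item The module $\theta_p\hI_\sigma$ is an extension of $\hI_\sigma$ and $\hI_{\sigma s_p}$. If $\sigma s_p>\sigma$, then $\hI_{\sigma s_p}$ is the cokernel of $\upsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We saw that $V$ factors through $\theta^{\mathrm{on}}$, and $\theta^{\mathrm{on}}\theta^{\mathrm{out}}\simeq R\otimes_{R^{s_p}}(-)$ by \cite{So90,BG99}. This gives the formula. Since $\theta^{\mathrm{on}}\upsilon$ is split injective, $V(\upsilon)$ is injective. Its image is killed by $x_p\otimes1-1\otimes x_p$. The kernel of this element is the stated subspace, which has dimension $\dim V(M)$.

(2) Filter a finite-dimensional representation by its weights, with the highest weight as a submodule for the Borel subgroup. This gives the extension, with the shorter of $\sigma,\sigma s_p$ as the submodule. Let $\sigma s_p>\sigma$. The map $\upsilon$ commutes with $R$ and with the $t_i$, so its composite with the projection to $\hI_{\sigma s_p}$ vanishes. It is therefore an endomorphism of $\hI_\sigma$. By (1) it acts on $V$ by a unit, and by Lemma \ref{lem:intertw} it equals that unit.
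\end{proof}

A \emph{Bott--Samelson module} is a module
\[
P=\theta_{p_d}\cdots\theta_{p_1}\hI_e,
\]
for any word $(p_1,\dots,p_d)$ and any choice of types. It is projective. The ring
\[
\Lambda_P=R\otimes_{R^{s_{p_d}}}\cdots\otimes_{R^{s_{p_1}}}R,
\]
whose last factor is $\C[[t]]$, acts on $P$. Let $x_p^{(j)}$ be the variables of the factor that comes from $\theta_{p_j}$, let $x^{(0)}_p=t_p$, and put $e_j=x^{(j)}_{p_j}-x^{(j-1)}_{p_j+1}$. Let $P^{(j)}$ be the module with $\theta_{p_j}$ omitted. Lemma \ref{lem:wall} gives the following by induction on $d$.
\begin{enumerate}
\item[(P1)] $V(P)=\Lambda_P$. The map $P^{(j)}\to P$ given by $\upsilon$ induces on $V$ an injective $\Lambda_P$-linear map with image $e_j\Lambda_P$.
\item[(P2)] If the word is a reduced word for $\sigma$, then $\hI_\sigma$ is the cokernel of $\bigoplus_jP^{(j)}\to P$.
\item[(P3)] $P$ has a $\Lambda_P$-stable filtration with quotients $\hI_{\sigma(v)}$, where $v$ runs over the $2^d$ subwords and $\sigma(v)$ is the product of $v$. The ring acts on them by homomorphisms $c\mapsto c(v)\in\C[[t]]$. These identify $\Lambda_P$ with $\prod_v\C[[t]]$ once the $t_i-t_j$ with $i\neq j$ in one class are inverted.
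\end{enumerate}

By (P3), $P$ embeds in $\bigoplus_v\hI_{\sigma(v)}$. By (P2) and Casselman's subrepresentation theorem, every object of $\calA$ is a quotient of a finite sum of Bott--Samelson modules. Consequently:
\begin{enumerate}
\item[(P4)] Every object of $\calA$ is a subquotient of a finite sum of modules $\widehat M/\frakm^k$ with $M$ a principal series.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{SBOs for $(GL(n+1,\R),GL(n,\R))$}\label{sec:main}

This section defines the map $z$ and states the main results. For $M\in\calA$ and $M'\in\calA'$ put
\[
T(M,M')=B(\Phi M,\Phi M')^*.
\]
We extend $T$ to pro-objects by inverse limits. It is right exact in each variable.

\subsection{Rankin--Selberg integrals}

A vector $f\in\Phi M$ has a Whittaker function $W_f$ with values in $V(M)$. For $\Re s\gg0$ put
\[
Z(s,f,f')=\int_{N'\backslash G'}W_f(g)\otimes W_{f'}(g)\,|\det g|^{s-1/2}\,dg,
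\]
where $N'$ is the upper unitriangular subgroup. For products of blocks, let $Z^\circ$ be $Z$ divided by the $L$-factor of the pair.

\begin{fact}[Jacquet {\cite[\S\S2, 8]{Ja09}}]\label{fact:J}
\begin{enumerate}
\item For principal series in any order, with Whittaker functions given by Jacquet integrals, $Z^\circ$ is a family of continuous bilinear forms that is entire in $s$ and in the exponents.
\item For standard modules, $Z^\circ$ is entire in $s$ and is a non-zero bilinear form for each $s$.
\end{enumerate}
\end{fact}

Let $\mathcal N=\{(p,q):\mu_p+\mu'_q+\frac12\in-\N\}$ and define
\begin{equation}\label{eq:z}
z(f,f')=\Big[\prod_{(p,q)\in\mathcal N}(\kappa+x_p+x'_q)\cdot Z(\tfrac12+\kappa,f,f')\Big]_{\kappa=0}.
\end{equation}
By Fact \ref{fact:J}(1), the bracket is holomorphic at $\kappa=0$ and continuous in $(f,f')$ for the modules $\widehat M/\frakm^k$ of (P4). As $V$ is exact, the same holds for their subquotients, and so for all objects. We obtain a natural map
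\[
z\colon T(M,M')\longrightarrow V(M)\otimes V(M').
\]

For blocks $\delta,\delta'$ let $o(\delta,\delta')$ be the order of the pole at $s=\frac12$ of their $L$-factor, computed with the exponents $\mu,\mu'$. For products of blocks $M,M'$ put
\[
g(M,M')=\prod_{(p,q)\in\mathcal N}(x_p+x'_q)\Big/\prod_{\delta,\delta'}(y_\delta+y'_{\delta'})^{o(\delta,\delta')}\ \in R_M\hot R'_{M'}.
\]
It is a product of forms $y_\delta+y'_{\delta'}$. If $M,M'$ are principal series, then on $T(\widehat M,\widehat M')$
\begin{equation}\label{eq:zg}
z=(\text{unit})\cdot g(M,M')\cdot Z^\circ(\tfrac12).
\end{equation}

\subsection{Classification of SBOs}

Let $P,P'$ be Bott--Samelson modules with the types of $I,I'$. Let $X_P$ be the variety of sequences of flags $F^{(0)},\dots,F^{(d)}$ such that $F^{(0)}$ is the standard flag and $F^{(j)}$ differs from $F^{(j-1)}$ at most in the member indexed by $p_j$. Here a flag means a complete flag in the coordinate subspace of each class. Put $X=X_P\times X_{P'}$.

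Let $\TT$ be the product of the two complex diagonal tori. It acts on the cell $(i,a)$ with weight $t_i+t'_a$. Equivariant Chow groups are completed, so they are modules over $S=\C[[t,t']]$. The projective bundle formula gives
\[
\Lambda:=\Lambda_P\hot\Lambda_{P'}=A^{\TT}_*(X),\qquad x^{(j)}_p=c_1(F^{(j)}_p/F^{(j)}_{p-1}).
\]
The fixed points $v\in X^\TT$ are the pairs of subwords, and $c(v)$ is the restriction of $c$ to $v$. From now on $j$ runs over the letters of both words. The divisor $X_j=\{F^{(j)}=F^{(j-1)}\}$ is the variety of the words with the letter $j$ omitted, and its class is $-e_j$.

For a point of $X$ with last flags $F,F'$, put
\[
H(F,F')=\sum_{\mu_p+\mu'_q-1/2\in\N}F_p\otimes F'_q,
\]
and let $\oY\subset X\times E$ be defined by $\alpha\in H(F,F')$. At a fixed point $v$ this is a coordinate subspace $H_v$. Define
\[
g_v=\prod_{(i,a)\text{ in }E,\text{ not in }H_v}(t_i+t'_a),\qquad
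\frakJ=\{c\in\Lambda:\ g_v\text{ divides }c(v)\text{ for all }v\in X^\TT\}.
\]

Suppose that the words are reduced words for $w$ and $w'$. Then $X\setminus\bigcup_jX_j$ is the product of the Schubert cells of $w$ and $w'$, which is $U\times U'$. The part of $\oY$ above it is $Y$.

\begin{theorem}\label{thm:class}
For arbitrary words, $z$ and the push-forward to $X\times E$ are isomorphisms
\[
T(P,P')\xrightarrow{\ \sim\ }\frakJ\xleftarrow{\ \sim\ }A^\TT_*(\oY).
\]
For reduced words for $w,w'$ they induce $T(\hI_w,\hI'_{w'})\simeq A^\TT_*(Y)$ and
\[
B(I,I')^*\simeq A_*(Y)\simeq\frakJ\Big/\Big(\frakm\frakJ+\sum_j\frakJ\cap e_j\Lambda\Big),
\]
where $\frakm$ is the maximal ideal of $S$.
\end{theorem}

\subsection{Construction of SBOs}

For reduced words and $c\in\frakJ$, let $c|_Y$ be the image of $c$ in $A_*(Y)$.

\begin{theorem}\label{thm:cons}
Let $\varphi\in A_*(Y)^*$. For $f\in I$ and $f'\in I'$, choose lifts $\tilde f\in\Phi P$ and $\tilde f'\in\Phi P'$. Then $\varphi(z(\tilde f,\tilde f')|_Y)$ does not depend on the lifts and defines an element of $B(I,I')$. Every element arises from a unique $\varphi$.
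\end{theorem}

The proof has four steps. Step 1 computes $T$ on deformed standard modules, and Step 2 on Bott--Samelson modules. Step 3 computes $A_*^\TT(\oY)$, and Step 4 passes to the quotient.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm:class} and \ref{thm:cons}: Steps 1 and 2}\label{sec:proof1}

This section contains the representation-theoretic half of the proof. Let $\dd$ be the product of all $x_p-x_q$ and $x'_p-x'_q$, over ordered pairs $p\neq q$ in one class. It is invariant under $W\times W'$, so it acts on $\Lambda$ as an element of $S$. Call $c\in V(P)\hot V(P')$ \emph{admissible} if $\dd^kc\in zT(P,P')$ for some $k$.

\subsection{Step 1: Standard modules}

Let $\delta=D(a,b)\subset\chi_1\times\chi_2$ and $\delta'=D(a',b')\subset\chi'_1\times\chi'_2$, and let $\chi'$ be a character of exponent $r$. Then
\[
L(s,\delta\times\chi')=\Gamma_\C(s+a+r),\qquad
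L(s,\delta\times\delta')=\Gamma_\C(s+a+a')\,\Gamma_\C(s+\max(a+b',b+a')).
\]
Also, $o(\chi,\chi')=1$ exactly when $\chi\chi'|\cdot|^{1/2}=x^{-k}$ with $k\in\N$. It follows that
\begin{align}
o(\delta,\chi')&=\min_{(\chi_1,\chi_2)}\big(o(\chi_1,\chi')+o(\chi_2,\chi')\big),\label{eq:o1}\\
o(\delta,\delta')&=\min\big(o(\delta,\chi'_1)+o(\delta,\chi'_2),\ o(\chi_1,\delta')+o(\chi_2,\delta')\big).\label{eq:o2}
\end{align}
The first minimum is over the two choices of $(\chi_1,\chi_2)$.

\begin{lemma}\label{lem:div}
Let $c$ be admissible, and let $\phi\colon P\to\hD$ and $\phi'\colon P'\to\hD'$ be morphisms to deformed standard modules. Then $g(\Delta,\Delta')$ divides $(\phi\otimes\phi')c$.
\end{lemma}

\begin{proof}
Let $M$ be a principal series obtained from $\Delta$ by replacing each discrete series block with one of its two pairs $(\chi_1,\chi_2)$. Then $\hD$ embeds in the quotient $\widehat M\otimes_RR_\Delta$ of $\widehat M$. On $V$ this embedding is multiplication by a non-zero element of $R_\Delta$. That element is prime to all forms $y_\delta+y'_{\delta'}$, so it does not affect divisibility by them. Since $P$ is projective, $\phi$ lifts to $\tilde\phi\colon P\to\widehat M$. Define $M'$ and $\tilde\phi'$ likewise.

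The element $g(M,M')$ is prime to $\dd$, so by \eqref{eq:zg} it divides $(\tilde\phi\otimes\tilde\phi')c$. Reduce from $R$ to $R_\Delta$ and let $M$ vary. By \eqref{eq:o1}, $g(\Delta,M')$ divides $(\phi\otimes\tilde\phi')c$. By symmetry, $g(M,\Delta')$ divides $(\tilde\phi\otimes\phi')c$. Thus $(\phi\otimes\phi')c$ is divisible by the images of both in $R_\Delta\hot R'_{\Delta'}$. By \eqref{eq:o2} their least common multiple is $g(\Delta,\Delta')$.
\end{proof}

The next statement is proved in Appendix \ref{app:multone}.

\begin{proposition}\label{prop:multone}
If $\pi$ and $\pi'$ are standard modules of $G$ and $G'$, then $\dim B(\pi,\pi')\leq1$.
\end{proposition}

\begin{proposition}\label{prop:std}
For standard modules $\Delta\in\calA$ and $\Delta'\in\calA'$, the map $z$ is an isomorphism from $T(\hD,\hD')$ onto the ideal of $R_\Delta\hot R'_{\Delta'}$ generated by $g(\Delta,\Delta')$.
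\end{proposition}

\begin{proof}
By the commutation rule for blocks, a product of blocks is standard whenever the larger exponents $a$ weakly decrease within each class. So $\Phi\Delta$ and $\Phi\Delta'$ are standard. By Proposition \ref{prop:multone} and Nakayama's lemma, $T(\hD,\hD')$ is cyclic. Let $h$ be the image of a generator under $z$.

The module $\hD$ has a simple top, so it is a quotient of a Bott--Samelson module, and so is $\hD'$. By Lemma \ref{lem:div}, $g=g(\Delta,\Delta')$ divides $h$. Now restrict to the line $y_\delta=\kappa$, $y'_{\delta'}=0$, which is the twist by $|\det|^\kappa$. There $z=\kappa^{\#\mathcal N}Z(\frac12+\kappa)$. By Fact \ref{fact:J}(2), $h$ has order $\#\mathcal N-\sum o(\delta,\delta')=\deg g$ on this line. Hence $h/g$ is a unit. Injectivity follows because $R_\Delta\hot R'_{\Delta'}$ is a domain.
\end{proof}

\subsection{Step 2: Bott--Samelson modules}

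\begin{proposition}\label{prop:lattice}
The map $z$ is injective on $T(P,P')$, and its image is the set of admissible elements.
\end{proposition}

\begin{proof}
Use the filtrations of Proposition \ref{prop:flag}. Let $T_k$ be the sum of the images of $T(P_{\leq l},P'_{\leq l'})$ in $T(P,P')$ for $l+l'=k$. Let $V_k$ be the corresponding sum of the $V(P_{\leq l})\hot V(P'_{\leq l'})$. Consider
\[
\bigoplus T(\hD,\hD')\longrightarrow T_k/T_{k-1}\xrightarrow{\ z\ }V_k/V_{k-1}=\bigoplus R_\Delta\hot R'_{\Delta'},
\]
where the sums run over the pairs of summands with $\ell(\Delta)+\ell(\Delta')=k$. The first map is surjective by right exactness. The composite is injective by Proposition \ref{prop:std}. Hence $z$ is injective.

Let $c\in V_k$ be admissible, and let $\bar c$ be its component at a pair $(\Delta,\Delta')$, with $l=\ell(\Delta)$ and $l'=\ell(\Delta')$. Let $h$ be a high power of the product of those $x_p-x_q$, $p<q$, for which $(p\ q)$ is not a $2$-cycle of $\Delta$. It is non-zero in $R_\Delta$. A standard module $\Delta_1$ with $\ell(\Delta_1)>l$ has a $2$-cycle that $\Delta$ lacks, so $h$ kills $P/P_{\leq l}$. We get a morphism
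\[
\phi\colon P\xrightarrow{\ h\ }P_{\leq l}\longrightarrow\hD,
\]
and likewise $h'$ and $\phi'$.

Since $\phi$ kills $P_{\leq l-1}$ and $\phi'$ kills $P'_{\leq l'-1}$, we have $(\phi\otimes\phi')c=hh'\bar c$. By Lemma \ref{lem:div}, $g(\Delta,\Delta')$ divides $hh'\bar c$, and hence it divides $\bar c$. By Proposition \ref{prop:std} we may subtract an element of $zT_k$ from $c$ to get an admissible element of $V_{k-1}$. Induction on $k$ shows that $c$ lies in the image of $z$.
\end{proof}

\begin{proposition}\label{prop:TJ}
We have $zT(P,P')=\frakJ$.
\end{proposition}

\begin{proof}
Let $v\in X^\TT$, and let $M,M'$ be the principal series attached to $v$ in (P3). We first check that $g(M,M')=g_v$. Let $\chi,\chi'$ be the characters of $\Phi M,\Phi M'$ in positions $i,a$. The factor $t_i+t'_a$ occurs in $g(M,M')$ when $\chi\chi'|\cdot|^{1/2}$ has exponent in $-\N$ and is not algebraic. This says that $\chi\chi'|\cdot|^{-1/2}$ is algebraic of negative degree. Equivalently, $(i,a)$ is a cell of $E$ and not of $H_v$.

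Now invert $\dd$. By Lemma \ref{lem:intertw}, $\widehat M$ and $\widehat M'$ become isomorphic to deformed standard modules. So Proposition \ref{prop:std} gives $zT(\widehat M,\widehat M')[\dd^{-1}]=g_vS[\dd^{-1}]$. By (P3),
\[
zT(P,P')[\dd^{-1}]=\prod_vg_vS[\dd^{-1}].
\]
Since $g_v$ is prime to $\dd$, the admissible elements are exactly the elements of $\frakJ$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm:class} and \ref{thm:cons}: Steps 3 and 4}\label{sec:proof2}

We turn to the geometric half. General properties of Chow groups are taken from \cite{Fu98,Br97}.

\subsection{Step 3: The Chow group of $\oY$}\label{sec:step3}

\begin{proposition}\label{prop:chow}
The push-forward $A^\TT_*(\oY)\to A^\TT_*(X\times E)=\Lambda$ is injective with image $\frakJ$.
\end{proposition}

\begin{proof}
Consider the matrices supported on the cells with $m_{ia}\in\Z$. The stabilizer of a pair of flags has finitely many orbits on them, indexed by partial permutation matrices $\rho$. Thus such a matrix has a \emph{position} $\rho$ relative to any pair of flags.

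A point of $X$ gives a sequence of pairs of flags: we run first through the letters of $P$, then through those of $P'$. Stratify $X\times E$ by the sequence $(\rho_0,\rho_1,\dots)$ of positions of $\alpha$. The closed subset $\oY$ is a union of strata. Number the strata $O_1,O_2,\dots$ so that each $Z_k=O_1\cup\dots\cup O_k$ is closed and $\oY$ is one of the $Z_k$.

Fix a stratum $O=O_k$ and put $\rho=\rho_0$. Let $\TT_\rho$ be the stabilizer of $\rho$, and let $S_\rho$ be the quotient of $S$ by the $t_i+t'_a$ with $(i,a)\in\rho$. We claim that $O$ is smooth and that $A^\TT_*(O)$ is free over $S_\rho$.

The cells of $E$ form rectangles with disjoint sets of rows and of columns, one for each type. Apply Gaussian elimination in each rectangle. It shows that $\rho\in E$, and that the elements of $E$ in position $\rho$ form one orbit of a connected solvable group containing $\TT$. This orbit is an affine space bundle over $\TT\rho$.

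Each further letter moves one flag in a projective line. If the two rows (or columns) of the current position that are involved both vanish, the position is constant on this line. Otherwise one of the two root subgroups acts on the partial permutation matrix trivially, or in a way that is undone by an operation on the other side. The position then takes one value on an affine line and another at the remaining point. So $O$ is built by passing repeatedly to a $\mathbb P^1$-bundle, to a section of one, or to the complement of a section. This proves the claim.

The torus $\TT_\rho$ has distinct weights on $\C^{n+1}$ and on $\C^n$, so its fixed points in $X$ are those of $\TT$. Its fixed space in $E$ is spanned by the cells of $\rho$. Hence $O^{\TT_\rho}$ is a finite union of orbits $\{v\}\times\TT\rho$, and the normal bundle of $O$ has no zero $\TT_\rho$-weight along them.

Let $r_k$ be the restriction from $\Lambda$ to $O^{\TT_\rho}$. The composite of $A^\TT_*(Z_k)\to\Lambda$ with $r_k$ is restriction to $O$, followed by restriction to $O^{\TT_\rho}$ and multiplication by the Euler class of the normal bundle. The second map is injective by the claim and the localization theorem. The third is injective because there is no zero weight. So the kernel of the composite is the image of $A^\TT_*(Z_{k-1})$.

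Descending induction on $k$ now shows that $A^\TT_*(\oY)\to\Lambda$ is injective. It also shows that the image is the common kernel of the $r_k$ with $O_k\not\subset\oY$. Thus $c$ lies in the image if and only if $c(v)$ vanishes in $S_\rho$ whenever $\rho\in E$ and $\rho\notin H_v$. It suffices to test matrices $\rho$ with a single cell, and these give the definition of $\frakJ$.
\end{proof}

\subsection{Step 4: Passing to the quotient}

\begin{proof}[Proofs of Theorems \ref{thm:class} and \ref{thm:cons}]
The first assertion is the combination of Propositions \ref{prop:lattice}, \ref{prop:TJ} and \ref{prop:chow}.

Take reduced words, and let $\Lambda_j$, $\frakJ_j$, $\oY_j$ belong to the words with the letter $j$ omitted. By (P2), $T(\hI_w,\hI'_{w'})$ is the cokernel of a map $\bigoplus_j\frakJ_j\to\frakJ$. By the excision sequence, $A^\TT_*(Y)$ is the cokernel of $\bigoplus_jA^\TT_*(\oY_j)\to A^\TT_*(\oY)$, which is again a map $\bigoplus_j\frakJ_j\to\frakJ$.

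In both cases $\frakJ_j\to\frakJ$ is the restriction of a $\Lambda$-linear isomorphism $\Lambda_j\to e_j\Lambda$. In the first case this is (P1), and in the second it is the push-forward along $X_j\subset X$. The two isomorphisms differ by a unit of $\Lambda_j$, so they give the same image of the ideal $\frakJ_j$. This image is $\frakJ\cap e_j\Lambda$, because $e_j(v)$ is prime to $g_v$ for $v\in X_j$ and is zero otherwise. The two cokernels therefore coincide.

Finally, reduce modulo $\frakm$. Right exactness gives $B(I,I')^*$ on one side, and \cite[\S2.3]{Br97} gives $A_*(Y)$ on the other. The resulting isomorphism sends evaluation at $(f,f')$ to $z(\tilde f,\tilde f')|_Y$. This proves Theorem \ref{thm:cons} as well.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zeros of the holomorphic family}\label{sec:zeros}

In this section we locate the holomorphic family in $A_*(Y)^*$. By \cite{LLSS} and the comparison made in \cite{DF}, the bilinear form of $\mathbf A_{\xi,\lambda}^{\eta,\nu}$ is $Z^\circ(\frac12)$ times a nowhere vanishing function of the parameters.

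\begin{proof}[Proof of Theorem \ref{C}]
Let $v$ be the origin of $U\times U'$. The fibre of $Y$ over $v$ is $E\cap H$. Let
\[
\iota^!\colon A^\TT_*(Y)\to A^\TT_*(E\cap H)=S
\]
be the refined Gysin map and $\mathfrak a$ its image. Gysin maps commute with push-forward, so $c(v)=g_v\,\iota^!c$ for $c\in\frakJ$. Comparison with \eqref{eq:zg} shows that $\iota^!$ is $Z^\circ(\frac12)$ up to a unit. Hence (ii) holds if and only if $\mathfrak a=S$.

(i)$\Rightarrow$(ii). By Nakayama's lemma $A^\TT_*(Y)$ is cyclic, so $\mathfrak a$ is principal. It contains a power of $\dd$ by the proof of Proposition \ref{prop:TJ}. It also contains the image of the class of $U\times U'\times\{0\}$, which is the product of the $t_i+t'_a$ over the cells of $E\cap H$. These two elements are coprime, so $\mathfrak a=S$.

(ii)$\Rightarrow$(iii). The non-equivariant Gysin map is non-zero, so $Y$ contains a subvariety of dimension $\dim(U\times U')+\dim(E\cap H)$. A one-parameter subgroup of $\TT$ contracts $U\times U'$ to $v$. By semicontinuity, no fibre of $Y\to U\times U'$ has larger dimension than $E\cap H$. So the generic fibre has this dimension, and then every fibre does.

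(iii)$\Rightarrow$(i). Here $Y$ is a vector bundle over an affine space.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{SBOs between vector bundles over flag varieties}\label{sec:bundles}

The purpose of this section is to match the rank one intertwining operators with the Gysin maps $\spe_i$.

\begin{proof}[Proof of Theorem \ref{D}]
The finite-dimensional submodule of a principal series is the common kernel of the rank one intertwining operators attached to the simple roots. Dualizing and inducing, we see that $I_\Sigma$ is the quotient of $I$ by the images of the operators
\[
K_i\colon I(s_i\xi,s_i\lambda)\to I\qquad(i\in\Sigma).
\]
The dual of $J^{\Sigma'}$ is a quotient of $I'$ of the same kind. So it suffices to show that, under Theorem \ref{thm:class}, $K_i$ induces a non-zero multiple of $\spe_i$.

Mark the objects attached to $I(s_i\xi,s_i\lambda)$ with a star. We have $w^\star=s_iw$, and we take for it the reduced word $(i,p_1,\dots,p_d)$. Consider
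\[
\theta_i\hI^\star_e\longrightarrow\hI^\star_{s_i}\longrightarrow\hI_e.
\]
The second map is the rank one intertwining operator, which exchanges $t_i$ and $t_{i+1}$. It goes from increasing to decreasing exponents, so its kernel at $t=0$ is not generic and it is an isomorphism on $V$. Applying $\theta_{p_d}\cdots\theta_{p_1}$ gives a morphism $P^\star\to P$. On $V$ this is, up to a unit, restriction to the fibre $X$ of the first projection $X^\star\to\mathbb P^1$ over the point $s_i$.

In particular, the composite $P^\star\to\hI_w$ kills $V$ of the kernel of $P^\star\to\hI^\star_{w^\star}$. By Lemma \ref{lem:intertw} it descends to a map $\hI^\star_{w^\star}\to\hI_w$. This map and the deformation of $K_i$ are both isomorphisms on $V$, so by the same lemma they agree up to a unit.

Refined Gysin maps commute with push-forward and with restriction to open subsets. Hence the induced map $\frakJ^\star\to\frakJ$ is, up to a unit, the Gysin map $A^\TT_*(\oY^\star)\to A^\TT_*(\oY)$. On the open cell, the projection to $\mathbb P^1$ is the coordinate $u_{i,i+1}$. We therefore obtain $\spe_i$ on the quotients.
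\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{SBOs for $(GL(3,\R),GL(2,\R))$}\label{sec:GL3}

We finish by computing $A_*(Y)$ for $n=2$ and comparing the result with \cite{DKP}. The following varieties occur, where $x,y,y'$ are vectors and $r$ is a scalar.
\[
\begin{array}{c|l|c}
&\text{equations}&\dim A_*\\ \hline
\text{(a)}&x\otimes y=0&2\\
\text{(b)}&x\cdot y=0&2\\
\text{(c)}&x\cdot y=x\cdot y'=0\quad(x,y,y'\in\C^2)&2\\
\text{(d)}&x\cdot y=0,\ rx=0\quad(x,y\in\C^2)&2\\
\text{(e)}&x_1y_1+x_2y_2=x_1y_3=0&3\\
\text{(f)}&x_1y_1=x_1y_2=x_2y_2=0&3\\
\text{(g)}&x_1y_1=x_2y_2=0&4\\
\text{(h)}&x_1x_2x_3x_4=0&4
\end{array}
\]
The variety (b) is the cone over a smooth quadric of even dimension. Each of the others has a stratification by vector bundles over open subsets of affine spaces, with exactly one stratum dense in each irreducible component. So $\dim A_*$ is the number of components. For (a), (c), (d), use $x=0$ and $x\neq0$. For (e), (f), use $x=0$, $x_1=0\neq x_2$ and $x_1\neq0$. For (g), (h), remove the four linear components one at a time.

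\begin{proof}[Proof of Theorem \ref{E}]
The variety $Y$ is a product over the classes, and at most one factor is not an affine space. Pad this factor to size $3\times2$, using first rows with very large $\lambda_i$ and last columns with still larger $\nu_a$. This multiplies it by a vector space and creates no links. So we may assume that all $m_{ia}$ are integers.

Renumber the rows by decreasing $\lambda_i$ and the columns by increasing $\nu_a$. Then $H$ consists of the first $l_1\geq l_2$ cells of the two columns, and $U,U'$ become lower triangular. Their coordinates are $u_{21},u_{31},u_{32}$ and $u'$, some of which may be absent, that is, zero. Put $v_1=u_{21}u_{32}-u_{31}$, which is absent exactly when $u_{31}$ is, and $v_2=-u_{32}$. The columns $a,b$ of $\alpha\in E$ must satisfy
\[
a\in F_{l_1},\quad b-u'a\in F_{l_2},\qquad\text{where } F_1=\C(1,u_{21},u_{31}),\quad F_2=(v_1,v_2,1)^\perp.
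\]
Put $\epsilon_p=+$ if $(p,1)$ is a cell of $E$, and $\epsilon_p=-$ otherwise. Each entry of $\alpha$ outside $H$ is determined by its own equation. We eliminate these entries and allow unitriangular changes of the remaining ones.

\emph{Case 1: $u'$ is absent, or $l_1=l_2$, or the two columns of $E$ agree.} Then $u'$ can be removed from the equations, and no link lies in a row. A column of length $1$ with a source $c_1$ gives $u_{p1}c_1=0$ for each sink $p$. A column of length $2$ with a sink gives $\sum v_pc_p=0$, summed over its sources $c_p$. Other columns give nothing.

If only one column gives equations, or if both do and $l_1=l_2$, we get (a), (b) or (c). If both do and $(l_1,l_2)=(2,1)$, then up to a common sign
\[
\begin{array}{c|l}
\epsilon&\text{equations}\\ \hline
{+}{-}{+}&u_{21}b_1=u_{32}a_2=0\\
{+}{+}{-}&u_{31}b_1=u_{31}a_1+u_{32}a_2=0\\
{+}{-}{-}&u_{21}b_1=v_1b_1=v_1a_1=0.
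\end{array}
\]

\emph{Case 2: $u'$ is present, $l_1>l_2$, and the columns of $E$ are complementary.} If $l_2=0$, we get $u'a=0$ together with the equations of the first column from Case 1. The remaining possibilities are as follows.
\[
\begin{array}{c|c|l}
(l_1,l_2)&\epsilon&\text{equations}\\ \hline
(3,2)&\epsilon_3=+&u'a_3=\sum_{\epsilon_p=-}v_pb_p\\
&\epsilon_3=-&\text{none}\\ \hline
(3,1)&\epsilon_1=+&u'a_p=0\quad(p>1,\ \epsilon_p=+)\\
&\epsilon_1=-&u'a_p=u_{p1}b_1\quad(\epsilon_p=+)\\ \hline
(2,1)&{+}{+}{+}&u'a_2=0\\
&{+}{+}{-}&u'a_2=u_{31}a_1+u_{32}a_2=0\\
&{+}{-}{+}&u'u_{21}u_{32}a_1=0\\
&{+}{-}{-}&v_1a_1=0\\
&{-}{+}{+}&u'a_2-u_{21}b_1=v_1b_1=0\\
&{-}{+}{-}&u'a_2-u_{21}b_1=u_{32}a_2=0\\
&{-}{-}{+}&u_{31}b_1=0\\
&{-}{-}{-}&\text{none}
\end{array}
\]

After the absent coordinates are set to zero, $Y$ is an affine space or the product of an affine space with one of (a)--(h). The quartic (h) occurs exactly at the exceptional parameters. In all other cases the monomials in the equations are in bijection with the links: the equation gives the sink, and the two factors give the source and the direction. Exactly two links, which are independent, occur only in (g). Exactly three links, with an independent pair, occur only in (e) and (f). Theorem \ref{A} now gives the result.
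\end{proof}

\begin{example}
Let $I$ be the space of smooth functions on the flag manifold of $\R^3$.

If $J$ is the space of $1$-forms on $\R\mathbb P^1$, the parameter is exceptional. By \cite[Thms.\ B and C]{DKP}, the three embeddings of $G'$ give $1$, $1$ and $2$ differential SBOs. By Theorem \ref{E} these span all SBOs.

If $J=C^\infty(\R\mathbb P^1)$, there are two independent links, so the multiplicity is again $4$. Now the cited theorems give only the three restriction maps. Thus there is a fourth SBO which is not a sum of differential ones, although the holomorphic family vanishes at this parameter.
\end{example}

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop:flag}}\label{app:flag}

We adapt the argument of \cite[\S3]{BGS96} to pro-objects. Let $K=O(n+1,\C)$. By localization \cite{BB93}, $\calA$ is equivalent to the category of $K$-equivariant perverse sheaves on the base affine space with generalized monodromy given by $\tilde\mu$; see also \cite[\S2]{BV21}. We use the following standard facts.

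The strata are the preimages of the $K$-orbits on the flag variety. They are indexed by involutions, have codimension $\ell$, and are affinely embedded, so that $j_!$ and $j_*$ are exact. On a stratum, $K$ acts with unipotent stabilizers and the quotient is a torus. The irreducible local systems $\mathcal L$ on it correspond to the standard modules $\Delta=j_!\mathcal L$ with the given involution \cite{HMSW87}. The iterated self-extensions of $\mathcal L$ form the category of finite-dimensional $R_\Delta$-modules, with the same higher Ext groups as in the equivariant derived category.

Let $\widehat{\mathcal L}$ correspond to $R_\Delta$. Then $j_!\widehat{\mathcal L}$ is projective among the sheaves supported on the closure of the stratum. So the identity of $\Delta$ lifts to a map $j_!\widehat{\mathcal L}\to\hD$. Both sides are topologically free over $R_\Delta$, so this is an isomorphism. For the open stratum we conclude that $\hI_e$ is projective.

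Let $Z_k$ be the union of the strata of codimension at least $k$. We show by descending induction on $k$ that a finitely generated projective $P$ on $Z_k$ has the required filtration. Let $j$ be the inclusion of $Z_k\setminus Z_{k+1}$. Since $j_*$ is exact, $j^*P$ is a sum of objects $\widehat{\mathcal L}$. The cokernel $\bar P$ of $j_!j^*P\to P$ is projective on $Z_{k+1}$, and it is filtered by induction. It remains to show that the kernel $Q$ vanishes.

The filtration gives $\mathrm{Ext}^{2}(\bar P,i_*\mathcal L)=0$ for the inclusion $i$ of any stratum in $Z_{k+1}$. A simple object $M$ on $Z_{k+1}$ embeds in some $i_*\mathcal L$, and $\mathrm{Ext}^1(\bar P,-)$ vanishes on the quotient. Hence $\mathrm{Ext}^2(\bar P,M)=0$. Moreover $\mathrm{Ext}^*(j_!j^*P,M)=0$ and $\mathrm{Ext}^1(P,M)=0$. The long exact sequences embed $\Hom(Q,M)$ in $\mathrm{Ext}^2(\bar P,M)$. As $Q$ is supported on $Z_{k+1}$, it is zero. \qed

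%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop:multone}}\label{app:multone}

We replace the blocks one at a time by characters in general position. Let $\delta$ be a block of $G_r$ $(r=1,2)$ or an irreducible principal series of $G_2$. Its \emph{leading exponents} are the larger exponent $a$ in the first case, and both exponents in the second.

\begin{lemma}\label{lem:remove}
Let $\tau$ be a representation of $G_{n+1-r}$, and let $\pi'$ be a representation of $G_n$ with infinitesimal character $(\nu'_1,\dots,\nu'_n)$. Suppose that $a+\nu'_k+\frac12\notin-\N$ for all $k$ and all leading exponents $a$ of $\delta$. Then $B(\delta\times\tau,\pi')$ is independent of $\delta$ up to isomorphism. For $r=2$ it is isomorphic to $B(\pi',\tau)$.
\end{lemma}

\begin{proof}
Realize $\Pi=\delta\times\tau$ as sections over the Grassmannian of $r$-planes in $\R^{n+1}$. The mirabolic group $G_n\ltimes\R^n$ has a closed orbit, consisting of the planes in $\R^n$, and an open one. Let $\Pi_1$ be the space of Schwartz sections over the open orbit. By Borel's lemma, $\Pi/\Pi_1$ has a complete filtration with quotients
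\begin{equation}\label{eq:closed}
\big(\delta|\det|^{1/2}\otimes S^k(\C^r)\big)\times\tau|_{G_{n-r}}\qquad(k\in\N).
\end{equation}
The stabilizer of a point of the open orbit acts on $\delta$ through the mirabolic subgroup of $G_r$. For $r=1$ this group is trivial, so $\Pi_0:=\Pi_1$ does not depend on $\delta$ as a $G_n$-module.

Let $r=2$. The Kirillov model of $\delta$ contains the Schwartz space $\mathcal S(\R^\times)$. The quotient is the space of asymptotic expansions at $0$, and it has a complete filtration by characters $\chi$ with exponents in the sets $a+\frac12+\N$. Let $\Pi_0\subset\Pi_1$ consist of the sections with values in $\mathcal S(\R^\times)$. Sending a plane to its intersection with $\R^n$ shows that $\Pi_1/\Pi_0$ has a complete filtration with quotients
\begin{equation}\label{eq:open}
\chi\times(\text{a smooth representation of }G_{n-1}).
\end{equation}
The space $\mathcal S(\R^\times)$ is induced from a non-trivial character of the unipotent subgroup of $G_2$. A Fourier transform along $\R^n$ therefore identifies $\Pi_0$ with the Schwartz sections, with fibre $\tau$, over the set of pairs of a vector and a covector with pairing $1$. This is the Schwartz induction of $\tau$ from $G_{n-1}$ to $G_n$. By Frobenius reciprocity, $B(\Pi_0,\pi')=B(\pi',\tau)$.

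It remains to show that the restriction $B(\Pi,\pi')\to B(\Pi_0,\pi')$ is bijective. Let $C(c)$ be the central element of $U(\mathfrak{gl}_n)$ that acts on the infinitesimal character $(\gamma_1,\dots,\gamma_n)$ by $\prod_k(c-\gamma_k)$. It is multiplicative under $\times$. So each of the modules \eqref{eq:closed} and \eqref{eq:open} is killed by a product of elements $C(c)$ with $c$ in the sets $a+\frac12+\N$. A continuous bilinear form has finite order along these filtrations. Hence any such form on $\Pi\times\pi'$ that vanishes on $\Pi_0\times\pi'$ is killed by a product of this kind, acting on the first variable.

On invariant forms the centre acts by the character $\omega$ attached to $-\nu'$. By hypothesis, $\omega$ is non-zero on all of the above products. So a form on $\Pi_0\times\pi'$ has at most one extension that is an $\omega$-eigenvector, which proves injectivity.

Given an invariant form on $\Pi_0\times\pi'$, choose a continuous extension $\beta$, using nuclearity and the Hahn--Banach theorem. Applying finitely many generators of $\ker\omega$ to $\beta$ gives forms that vanish on $\Pi_0\times\pi'$. They are killed by a central element $C$ with $\omega(C)=1$. Then $C\beta$ is an extension and an $\omega$-eigenvector. It is invariant because it is unique.
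\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:multone}]
Call a block \emph{isolated} if it is a character whose exponent is not congruent modulo $\frac12\Z$ to plus or minus any other exponent of $\pi$ or $\pi'$. We use induction on the number of other blocks, for all $n$ at once. If there are none, then $\pi$ and $\pi'$ are irreducible and \cite{SZ12} applies.

Otherwise consider the exponents of the non-isolated blocks of $\pi$, together with the negatives of those of $\pi'$. Suppose first that their largest real part is attained by a block $\delta$ of $\pi$. Then $\delta$ commutes with all blocks in front of it, so $\pi=\delta\times\tau$, and the hypothesis of Lemma \ref{lem:remove} holds. We may therefore replace $\delta$ by one or two isolated characters, and the induction hypothesis applies.

Suppose next that it is attained by a block of $\pi'$. Let $\delta_0$ be a product of two new isolated characters. Lemma \ref{lem:remove}, with $n+1$ in place of $n$, gives $B(\pi,\pi')\simeq B(\delta_0\times\pi',\pi)$. The automorphism $g\mapsto{}^tg^{-1}$ preserves the class of standard modules and changes the sign of all exponents. Applying it brings us to the first case.
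\end{proof}

\end{document}
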